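\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bV}{\mathbf V}
\newcommand{\ol}{\overline}

\begin{document}
\title[Scaling limits of Goldstone modes]{Scaling limits of the Goldstone modes of stochastic spin dynamics at fixed temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Langevin dynamics of the spin $O(n)$ model on $\Z^d$ and the stochastic Landau--Lifshitz--Gilbert dynamics of the Heisenberg model, in equilibrium at any temperature with positive spontaneous magnetization. For couplings $|x|^{-d-\alpha}$ with $0<\alpha\le 2$ and $\alpha<d$, we prove that the transverse magnetization converges to the solution of the linear stochastic equation predicted by hydrodynamic theory. Its damping and precession coefficients are given by a corrector. For couplings with a finite second moment, such as the nearest neighbor one, we prove that the time increments of the Langevin dynamics have a Gaussian diffusive limit. The proofs use no convexity, small parameter or spectral gap.
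\end{abstract}

\maketitle

\section{Introduction}

This paper is about the large scale behavior of the system of stochastic differential equations
\begin{equation}\label{sde}
dS_x=\big(P_xh_x+\kappa\, h_x\times S_x-(n-1)S_x\big)dt+\sqrt2\,P_x\,dB_x \ \ \text{for} \ \ x\in\Z^d .
\end{equation}
The spins $S_x$ belong to the unit sphere of $\R^n$, $n\ge2$, the $B_x$ are independent Brownian motions in $\R^n$, and
\[
P_x=I-S_x\otimes S_x,\qquad h_x=\sum_y J(x-y)S_y .
\]
The coupling $J\ge0$ is summable and includes the inverse temperature. With $\kappa=0$, \eqref{sde} is the Langevin dynamics of the spin $O(n)$ model. When $n=3$ we allow any $\kappa\in\R$, and \eqref{sde} is then the stochastic Landau--Lifshitz--Gilbert equation. The system starts from an ergodic Gibbs measure with magnetization $me_n$, $m>0$. The assumptions are listed in section~\ref{sec.cor}.
\smallskip

Since a continuous symmetry is broken, the components of the spins orthogonal to $e_n$, the Goldstone modes, relax slowly. They are described by the field
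\begin{equation}\label{field}
Y^\ep_t(\phi)=(a_\ep\ep^d)^{1/2}\sum_x\phi(\ep x)\cdot S_x(t/a_\ep)\ \ \text{for} \ \ \phi:\R^d\to e_n^\perp ,
\end{equation}
where $a_\ep$ is such that $a_\ep^{-1}\sum_xJ(x)(1-\cos(\ep k\cdot x))$ has a nontrivial limit $\psi(k)$. The hydrodynamic theory of ordered magnets (see Hohenberg and Halperin \cite{HH}, Mazenko \cite{Maz} and Garanin \cite{Gar}) predicts that, at every temperature below the critical one, these modes solve a closed linear equation with renormalized coefficients. The problem is to derive this from \eqref{sde}, keeping the temperature and the coupling fixed as $\ep\to0$.
\smallskip

We solve this problem for the long-range models $J(x)=\beta|x|^{-d-\alpha}$ with $0<\alpha\le2$ and $\alpha<d$, which are all the power laws with infinite second moment that have an ordered phase. The result (Theorem~\ref{thm.lr}) is that, for every $n\ge 2$ and every $\beta$ with positive spontaneous magnetization, $Y^\ep$ converges to the stationary solution of
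\begin{equation}\label{she}
\partial_tY=-\gamma\,\Psi Y+\ol\kappa\, e_n\times\Psi Y+\sqrt{2\gamma}\,\xi .
\end{equation}
Here $\Psi$ is the Fourier multiplier with symbol $\psi$, a multiple of $(-\Delta)^{\alpha/2}$ in this example, $\xi$ is a space-time white noise, and the precession term is absent if $\kappa=0$. The coefficients are given by a corrector and satisfy $m^2\le\gamma\le1$ and $|\ol\kappa-\kappa m|\le1-m^2$.
\smallskip

For couplings with a finite second moment and $\kappa=0$ our answer is partial (Theorem~\ref{thm.sr}). We prove that $Y^\ep_t-Y^\ep_0$ converges, with $a_\ep=\ep^2$, to a Gaussian process whose covariance is a superposition of diffusive modes. For the nearest neighbor model in $d\ge3$, and throughout the ordered phase, the limiting variances lie between $m^2$ and $1$ times those of \eqref{she} with $\gamma=1$. We do not prove that the superposition has a single term, as hydrodynamic theory predicts.
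\smallskip

Both results rest on the linearization of the Langevin dynamics, an operator $\cL$ on vector fields. It can be viewed as an elliptic operator on $\Z^d$ with the spins as a random environment. Its conductances, which for $n=2$ are $J(x-y)S_x\cdot S_y$, change sign, so that there is neither ellipticity nor a maximum principle. However, $\cL$ is a Hodge Laplacian and therefore nonnegative. For couplings with a finite second moment, this alone is enough to homogenize it. The effective coefficient is then an operator on the space $\cK$ of stationary harmonic fields, and we do not know this space.
\smallskip

For long-range couplings it is not necessary to know $\cK$. We show that the divergence of a slowly modulated element of $\cK$ depends, to leading order, only on the mean of that element, and is a linear function of the spins. This closes the equation for the perturbed test function built from the corrector, also when the dynamics is not reversible.

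\bigskip

The rigorous theory of such limits has been developed mainly for interface models with a convex potential. Funaki and Spohn \cite{FS} proved the hydrodynamic limit. Naddaf and Spencer \cite{NS} and Giacomin, Olla and Spohn \cite{GOS} obtained the static and dynamic fluctuations by homogenizing the operator of Helffer and Sj\"ostrand \cite{HS}, which in that setting is uniformly elliptic. Section~\ref{sec.sr} follows their strategy. Static limits for some nonconvex gradient models are proved by Buchholz, Cotar and Schweiger \cite{BCS}.
\smallskip

For spins on a sphere, the dynamical results we know of in the ordered regime involve a mean-field interaction or a second limit. Gao, Kirkpatrick, Marzuola, Mattingly and Newhall \cite{GKMMN} derive the harmonic map heat flow with a temperature that vanishes with the mesh; Ye and Zhu \cite{YZ} let $n\to\infty$; Bertini, Giacomin and Poquet \cite{BGP} and Becker and Menegaki \cite{BM} treat mean-field models. Caputo, Ott and Shapira \cite{COS} give a heuristic derivation of the stochastic heat equation for a chain at vanishing temperature, and point out that, at fixed temperature and for $d\ge2$, even a polynomial bound on the relaxation time is open. To the best of our knowledge, no scaling limit of \eqref{sde} in an ordered phase was known for a fixed summable $J$.
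\smallskip

Several of our tools are classical. The corrector is of the type introduced by Papanicolaou and Varadhan \cite{PV}. The way it is used follows Kipnis and Varadhan \cite{KV} and the nongradient method of Varadhan \cite{Var}, with Lemma~\ref{lem.key} in place of the classification of closed forms, whose usual proof needs a spectral gap. That lemma uses the infrared bound \cite{FSS,FILS}, and it reflects the observation, familiar in physics since \cite{FMN}, that the coefficient of $|k|^\alpha$ is not renormalized. Lemma~\ref{lem.hom} is a version, without a gap above the kernel, of the spectral germ of Birman and Suslina \cite{BS}.

\subsection*{Organization of the paper}
In section~\ref{sec.cor} we construct the corrector and the effective coefficients. Section~\ref{sec.lr} treats long-range couplings and section~\ref{sec.sr} those with a finite second moment. The Appendix contains the facts we need about the dynamics, and verifies the assumptions for the standard models.

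\subsection*{Notation}
The translations act by $\tau_xF(S)=F(S_{\cdot+x})$. The spherical gradient, divergence and Laplacian in $S_x$ are $D_x$, ${\rm div}_x$ and $\Delta_x$. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ in all Hilbert spaces, and $A\lesssim B$ if $A\le CB$ with $C$ independent of $\ep$. Fourier transforms on $\Z^d$ and $\R^d$ use the kernel $e^{-ik\cdot x}$, and the measures $dp$ and $dk$ in Fourier space include the factor $(2\pi)^{-d}$. We set
\[
(\Theta g)_x=\sum_yJ(y)(g_x-g_{x+y})\ \ \text{and}\ \ \theta(p)=\sum_yJ(y)(1-\cos (p\cdot y)).
\]
The space of Schwartz functions from $\R^d$ to $e_n^\perp$ is $\cS$.

\subsection*{Terminology}
A probability measure is a Gibbs measure if, for each $x$, the conditional law of $S_x$ given the other spins is proportional to $e^{h_x\cdot S_x}dS_x$. A function is smooth if it is a series $\sum_jF_j$, where each $F_j$ is a $C^\infty$ function of at most $r$ spins, $r$ does not depend on $j$, and $\sum_j\|F_j\|_{C^l}<\infty$ for all $l$. The algebra of smooth functions is $\cC$. It contains the components of $h_x$.

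\section{The corrector and the effective coefficients}\label{sec.cor}

We state the assumptions in subsection~\ref{ss.ass} and introduce the linearized operator in subsection~\ref{ss.lin}. Subsection~\ref{ss.stat} is about stationary vector fields, and the corrector is constructed in subsection~\ref{ss.cor}.

\subsection{The assumptions}\label{ss.ass}
Throughout the paper we assume that
\begin{equation}\label{J}
\begin{cases}
J:\Z^d\to[0,\infty) \text{ is even and summable, } J(0)=0,\\
\text{and the support of $J$ generates $\Z^d$,}
\end{cases}
\end{equation}
and that the initial law $\mu$ of \eqref{sde} satisfies
\begin{equation}\label{mu}
\begin{cases}
\text{$\mu$ is a translation invariant and ergodic Gibbs measure,}\\
\text{it is invariant under the orthogonal maps of $\R^n$ which fix $e_n$,}\\
\text{and $\E[S_0]=me_n$ with $m>0$.}
\end{cases}
\end{equation}
Where indicated, we also assume the infrared bound
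\begin{equation}\label{IR}
{\rm Var}\Big(\sum_xg_x\cdot S_x\Big)\le\int_{[-\pi,\pi]^d}\frac{|\hat g(p)|^2}{\theta(p)}\,dp\ \ \text{for all} \ \ g\in\ell^1(\Z^d;\R^n).
\end{equation}
For nearest neighbor and power law couplings, \eqref{mu} and \eqref{IR} hold in the usual ordered phases whenever the spontaneous magnetization is positive; see Lemma~\ref{lem.phase}. By Lemma~\ref{lem.dyn}, the solution of \eqref{sde} is stationary, and its time reversal has the law of the solution with parameter $-\kappa$.

\subsection{The linearized operator}\label{ss.lin}
Let $\bV$ be the Hilbert space of vector fields $X=(X_x)_{x\in\Z^d}$ with $X_x\in L^2(\mu;\R^n)$, $X_x\cdot S_x=0$ and $\|X\|^2=\sum_x\E|X_x|^2<\infty$. The subspace $\bV_\infty$ of smooth fields is defined like $\cC$, each term of the series being a field with a single nonzero component. For $F\in\cC$ and $X\in\bV_\infty$, set
\[
DF=(D_xF)_{x\in\Z^d}\in\bV_\infty\ \ \text{and}\ \ D^*X=-\sum_x({\rm div}_xX_x+h_x\cdot X_x)\in\cC .
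\]
Since $\mu$ is a Gibbs measure, $\la DF,X\ra=\E[F\,D^*X]$. This identity also defines $D^*X\in L^2(\mu)$ for each $X\in\bV$ such that $F\mapsto\la DF,X\ra$ is bounded in $L^2(\mu)$. On $\cC$, the generator of \eqref{sde} is
\[
L^\kappa=-D^*\sigma D,\ \ \text{where}\ \ (\sigma X)_x=X_x+\kappa\,S_x\times X_x .
\]
Note that $\la X,\sigma X\ra=\|X\|^2$. We write $L=L^0=\sum_x(\Delta_x+h_x\cdot D_x)$ and define $\cL:\bV_\infty\to\bV_\infty$ by
\begin{equation}\label{defL}
(\cL X)_x=-P_xLX_x+(n-3+h_x\cdot S_x)X_x-\sum_yJ(x-y)P_xX_y .
\end{equation}

\begin{lem}\label{lem.hodge}
The operator $\cL$ is symmetric and, for $F\in\cC$ and $X\in\bV_\infty$,
\begin{equation}\label{comm}
\cL DF=-DLF,\qquad D^*(\cL-DD^*)X=0,
\end{equation}
and
\begin{equation}\label{boch}
\|D^*X\|^2\le\la X,\cL X\ra .
\end{equation}
\end{lem}

\begin{proof}
By summation, it is enough to consider $F$ and $X$ which involve finitely many sites. Take any finite $\Lambda$ containing these sites and condition on the spins outside $\Lambda$. This gives a measure $e^{-U}d{\rm vol}$ on a product of spheres. Let ${\rm d}$ be the exterior derivative and ${\rm d}^*$ its adjoint for this measure. On one-forms, the Weitzenb\"ock formula reads
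\[
{\rm d}{\rm d}^*+{\rm d}^*{\rm d}=\nabla^*\nabla+{\rm Ric}+{\rm Hess}\,U .
\]
The $x$-components of the three terms on the right, applied to $X$, are
\[
-P_xLX_x-X_x,\quad (n-2)X_x\ \ \text{and}\ \ (h_x\cdot S_x)X_x-\sum_yJ(x-y)P_xX_y,
\]
and they add up to \eqref{defL}. The symmetry, \eqref{boch} and, since ${\rm d}^2=0$, the first identity in \eqref{comm} follow. The second identity is the adjoint of the first.
\end{proof}

The continuous symmetry enters through the computation behind Mermin's inequality \cite{Mer}.

\begin{lem}\label{lem.ward}
Let $A$ be an antisymmetric matrix of operator norm at most $1$, $g\in\ell^1(\Z^d)$ and $X_x=g_xAS_x$. Then $\|D^*X\|^2\le\la g,\Theta g\ra$.
\end{lem}

\begin{proof}
Since ${\rm div}_x(AS_x)=0$ and $S_y\cdot AS_x$ is antisymmetric in $(x,y)$,
\[
D^*X=-\frac12\sum_{x,y}J(x-y)(g_x-g_y)\,S_y\cdot AS_x .
\]
The derivative of $S_y\cdot AS_x$ along $X$ is $(g_y-g_x)AS_x\cdot AS_y$. Hence
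\[
\|D^*X\|^2=\la X,DD^*X\ra=\frac12\sum_{x,y}J(x-y)(g_x-g_y)^2\,\E[AS_x\cdot AS_y]\le\la g,\Theta g\ra. \qedhere
\]
\end{proof}

\subsection{Stationary vector fields}\label{ss.stat}
A stationary field $(\tau_xu)_{x\in\Z^d}$ is identified with its value at the origin, an element of
\[
\cH=\{u\in L^2(\mu;\R^n):u\cdot S_0=0\}.
\]
The map $\sigma$ acts on $\cH$ by $\sigma u=u+\kappa S_0\times u$. Let $\cH_\infty=\cH\cap\cC^n$. For $F\in\cC$ and $w\in\cH_\infty$, the stationary counterparts of $D$, $D^*$ and $\cL$ are
\begin{gather*}
\ol DF=\sum_yD_0\tau_yF,\qquad \delta w=-{\rm div}_0w-h_0\cdot w,\\
\cL_0w=-P_0Lw+(n-3+h_0\cdot S_0)w-\sum_yJ(y)P_0\tau_yw .
\end{gather*}
We also set $Rw=\cL_0w-\ol D\delta w$ and, for $b\in\R^n$, $\ol b=P_0b=\ol D(b\cdot S_0)$.
\smallskip

For $g\in\ell^2(\Z^d)$ and $u\in\cH$, let $g\otimes u=(g_x\tau_xu)_{x\in\Z^d}$, so that $\|g\otimes u\|=\|g\|\|u\|$. From now on $g$ is a slowly varying profile, that is, for a scalar Schwartz function $f$,
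\begin{equation}\label{g}
g_x=\ep^{d/2}f(\ep x).
\end{equation}
Then $\|g\|\to\|f\|$ as $\ep\to0$, and
\begin{equation}\label{N}
N_\ep(y):=\|g_{\cdot+y}-g\|\lesssim\min(\ep|y|,1),\qquad \la g,\Theta g\ra=\frac12\sum_yJ(y)N_\ep(y)^2\to0 .
\end{equation}
The definitions give
\begin{align}
D^*(g\otimes w)&=\sum_xg_x\tau_x\delta w,\notag\\
D_x\sum_zg_z\tau_zF&=g_x\tau_x\ol DF+\sum_y(g_{x+y}-g_x)\tau_xD_0\tau_yF,\notag\\
(\cL(g\otimes w))_x&=g_x\tau_x\cL_0w+\sum_yJ(y)(g_x-g_{x+y})P_x\tau_{x+y}w.\label{Lg}
\end{align}
By \eqref{N} and dominated convergence it follows that, in $\bV$ and as $\ep\to0$,
\begin{equation}\label{mod}
\begin{cases}
D\sum_xg_x\tau_xF=g\otimes\ol DF+o(1),\qquad \cL(g\otimes w)=g\otimes\cL_0w+o(1),\\[1mm]
(\cL-DD^*)(g\otimes w)=g\otimes Rw+o(1).
\end{cases}
\end{equation}
We will use the ergodic theorem in the form
\begin{equation}\label{erg}
\ep^d\sum_xf(\ep x)\tau_xG\to\E[G]\int_{\R^d} f\ \ \text{in}\ \ L^1(\mu),\ \ \text{for all}\ \ G\in L^1(\mu).
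\end{equation}

Let $\cX$ and $\cY$ be the closures in $\cH$ of $\ol D\delta\cH_\infty$ and $R\cH_\infty$.

\begin{lem}\label{lem.dec}
The operator $\cL_0$ is nonnegative and essentially self-adjoint on $\cH_\infty$. If $\cK$ is the kernel of its closure, then
\[
\cH=\cX\oplus\cK\oplus\cY,
\]
and the sum is orthogonal. Moreover, $\ol b\perp\cY$ for all $b\in\R^n$, and $AS_0\perp\cX$ for all antisymmetric $A$.
\end{lem}

\begin{proof}
Up to a bounded symmetric operator, $\cL_0$ is the nonnegative operator $-P_0L$. For the self-adjointness it is thus enough to show that, for $\lambda$ large, any $u\in\cH$ orthogonal to $(\lambda-P_0L)\cH_\infty$ vanishes. Let $G\in\cC^n$. Testing with $P_0G$ gives
\[
|\la u,(\lambda-L)G\ra|=|\la u,L(P_0G)-P_0LG\ra|\le C\|u\|(\|G\|+\|DG\|).
\]
For $\lambda\ge1$ the right-hand side is at most $2C\lambda^{-1/2}\|u\|\|(\lambda-L)G\|$. Since $(\lambda-L)\cC$ is dense in $L^2(\mu)$ by Lemma~\ref{lem.dyn}, $u=0$ if $\lambda$ is large.
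\smallskip

Next take $\|f\|=1$ in \eqref{g} and let $\ep\to0$. From \eqref{comm}, \eqref{boch} and \eqref{mod} we get, for $u,w\in\cH_\infty$ and $F\in\cC$, that $\la w,\cL_0w\ra\ge0$, that $\la Rw,\ol DF\ra=0$, and that
\begin{equation}\label{cs}
\la u,\ol D\delta w\ra^2\le\la w,\cL_0w\ra\,\limsup_{\ep\to0}\|D^*(g\otimes u)\|^2\le\la w,\cL_0w\ra\la u,\cL_0u\ra .
\end{equation}
The second fact shows that $\cX$ and $\ol b$ are orthogonal to $\cY$. The first inequality in \eqref{cs} and Lemma~\ref{lem.ward} show that $AS_0\perp\cX$.
\smallskip

If $u\in\cK$, there are $u_j\in\cH_\infty$ with $u_j\to u$ and $\cL_0u_j\to0$. Then \eqref{cs} gives $u\perp\cX$, and $u\perp\cY$ follows from the definition of $R$. Conversely, a field orthogonal to $\cX$ and $\cY$ is orthogonal to $\cL_0\cH_\infty$, and so belongs to $\cK$.
\end{proof}

We keep the notation $\cL_0$ for the closure and write $Q$ for the orthogonal projection on $\cK$.

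\subsection{The existence of a corrector}\label{ss.cor}

\begin{thm}\label{thm.cor}
Assume \eqref{J} and \eqref{mu}. For each $b\in e_n^\perp$ there exists a unique $\chi_b\in\cX$ such that
\begin{equation}\label{cell}
\sigma(\ol b+\chi_b)\perp\cX .
\end{equation}
There are constants $\gamma$ and $\ol\kappa$, with $\ol\kappa=0$ if $\kappa=0$, such that $v_b=\ol b+\chi_b$ satisfies
\begin{equation}\label{Gamma}
\E[\sigma v_b]=\Gamma b:=\gamma b+\ol\kappa\,e_n\times b\ \ \text{and}\ \ \la v_b,v_{b'}\ra=\gamma\, b\cdot b' .
\end{equation}
In addition, $m^2\le\gamma\le1$ and $|\ol\kappa-\kappa m|\le1-m^2$. If $\kappa=0$, then $v_b=Q\ol b$.
\end{thm}

\begin{proof}
The existence and uniqueness of $\chi_b$, and its linearity in $b$, follow from the Lax--Milgram lemma. If $\kappa=0$, then $v_b=Q\ol b$ because $\ol b\perp\cY$.
\smallskip

Let $O$ be an orthogonal map which fixes $e_n$, and is a rotation if $\kappa\ne0$. The map $u\mapsto Ou(O^{-1}\cdot)$ is unitary on $\cH$, preserves $\cX$ and commutes with $\sigma$. By uniqueness, $b\mapsto\E[\sigma v_b]$ commutes with all such $O$, which forces the form in \eqref{Gamma}. In view of \eqref{cell},
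\[
\gamma|b|^2=\la\ol b,\sigma v_b\ra=\la v_b,\sigma v_b\ra=\|v_b\|^2,
\]
and the second identity in \eqref{Gamma} follows by polarization.
\smallskip

Let $|b|=1$ and $r=(e_n\cdot S_0)b-(b\cdot S_0)e_n$. Then $\|r\|\le1$, $\la r,\ol b\ra=m$ and, by Lemma~\ref{lem.dec}, $r\perp\cX$. The distance from $\ol b$ to $\cX$ is therefore at least $m$. Hence $\gamma\ge m^2$, and the projection of $\ol b$ on $\cX$ has norm at most $(1-m^2)^{1/2}$. Since $S_0\times\ol b=S_0\times b$ is also orthogonal to $\cX$, testing \eqref{cell} with $\chi_b$ gives $\|\chi_b\|^2=-\la\chi_b,\ol b\ra$. It follows that
\[
\gamma=\|\ol b\|^2-\|\chi_b\|^2\le1\ \ \text{and}\ \ \|\chi_b\|^2\le1-m^2 .
\]
Finally, let $n=3$ and $c=e_3\times b$. Since $\la\ol c,\ol b\ra=0$ by symmetry and $c\times S_0\perp\cX$,
\[
\ol\kappa=\la\ol c,v_b\ra+\kappa\la c\times S_0,v_b\ra=\la\ol c,\chi_b\ra+\kappa m,
\]
and $|\la\ol c,\chi_b\ra|\le1-m^2$ by the previous bounds.
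\end{proof}

The corrector is never trivial for $b\neq0$. Indeed, $\chi_b=0$ would imply $\ol b\in\cK$. But $\cL_0\ol b$ is continuous and equals $(n-1)b$ at the constant configuration $e_n$, and $\mu$ has full support.

\section{The scaling limit for long-range couplings}\label{sec.lr}

The result is stated in subsection~\ref{ss.lrres}. Subsection~\ref{ss.aux} contains the a priori bounds and subsection~\ref{ss.key} the main estimate. The proof is completed in subsection~\ref{ss.lrproof}.

\subsection{The assumptions and result}\label{ss.lrres}
We assume that, for a continuous and positive function $j$ on the unit sphere of $\R^d$,
\begin{equation}\label{LR}
J(x)=|x|^{-d-\alpha}\big(j(x/|x|)+o(1)\big)\ \ \text{as}\ \ |x|\to\infty,\ \ \text{with}\ \ 0<\alpha\le2,\ \ \alpha<d .
\end{equation}
Set
\[
\begin{cases}
a_\ep=\ep^\alpha,\ \ \psi(k)=\int_{\R^d}(1-\cos (k\cdot z))\,j(z/|z|)|z|^{-d-\alpha}dz&\text{if}\ \ \alpha<2,\\[1.5mm]
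a_\ep=\ep^2\log(1/\ep),\ \ \psi(k)=\frac12\int_{|z|=1}(k\cdot z)^2j(z)\,dz&\text{if}\ \ \alpha=2 .
\end{cases}
\]
A comparison of sums with integrals shows that $\psi_\ep(k):=\theta(\ep k)/a_\ep$ converges to $\psi(k)$ locally uniformly, and that the profile \eqref{g} satisfies $\la g,\Theta g\ra\lesssim a_\ep$. Since $\theta(p)\gtrsim a_{|p|}$ near the origin and $\theta$ vanishes nowhere else in $[-\pi,\pi]^d$, we also have
\begin{equation}\label{low}
\psi_\ep(k)\gtrsim\min(|k|^\alpha,1)\ \ \text{in}\ \ [-\pi/\ep,\pi/\ep]^d .
\end{equation}
By the stationary solution of \eqref{she} we mean the Gaussian process
\begin{equation}\label{OU}
Y_t(\phi)=\sqrt{2\gamma}\int_{-\infty}^t\big\la e^{-(t-s)\Gamma\Psi}\phi,dW_s\big\ra,
\end{equation}
where $W$ is a cylindrical Brownian motion in $L^2(\R^d;e_n^\perp)$.

\begin{thm}\label{thm.lr}
Assume \eqref{J}, \eqref{mu}, \eqref{IR} and \eqref{LR}, and let $\gamma$ and $\ol\kappa$ be given by Theorem~\ref{thm.cor}. Then, as $\ep\to0$, $Y^\ep$ converges in law in $C([0,\infty);\cS')$ to the stationary solution of \eqref{she}.
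\end{thm}

In view of Lemma~\ref{lem.phase}, the theorem applies to $J(x)=\beta|x|^{-d-\alpha}$ throughout the ordered phase. It also applies, for $d\ge3$, to the nearest neighbor coupling plus an arbitrarily small positive multiple of $|x|^{-d-2}$. In that case $\Psi$ is a multiple of $-\Delta$ and, for $\kappa=0$, \eqref{she} is the Edwards--Wilkinson equation.

\subsection{Auxiliary results}\label{ss.aux}
For $b\in e_n^\perp$ and $g$ as in \eqref{g}, set
\begin{equation}\label{F}
F^\ep=\sum_xg_x\,b\cdot S_x,
\end{equation}
so that $Y^\ep_t(fb)=\sqrt{a_\ep}\,F^\ep(S(t/a_\ep))$ and $DF^\ep=g\otimes\ol b$.

\begin{lem}\label{lem.tight}
Under the assumptions of Theorem~\ref{thm.lr}, the family $(Y^\ep)$ is tight in $C([0,\infty);\cS')$ and, for $\phi\in\cS$,
\begin{equation}\label{var}
\limsup_{\ep\to0}\E\big[Y^\ep_t(\phi)^2\big]\le\int_{\R^d}\frac{|\hat\phi|^2}{\psi}\,dk .
\end{equation}
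\end{lem}

\begin{proof}
By \eqref{IR} and Poisson summation,
\[
\E\big[Y^\ep_t(\phi)^2\big]\le\int_{[-\pi/\ep,\pi/\ep]^d}\Big|\sum_{l\in\Z^d}\hat\phi(k+2\pi l/\ep)\Big|^2\frac{dk}{\psi_\ep(k)} .
\]
Since $\alpha<d$, \eqref{var} follows from \eqref{low} and dominated convergence.
\smallskip

By Mitoma's theorem \cite{Mit}, it remains to prove the tightness of each real process $Y^\ep(fb)$. Let $|b|=1$ and
\[
H^\ep_t=Y^\ep_t(fb)+\kappa\int_0^ta_\ep^{-1/2}D^*\big(g\otimes(S_0\times b)\big)(S(r/a_\ep))\,dr .
\]
By Lemma~\ref{lem.ward} the integrand is bounded in $L^2$, so the increment of the integral over $[s,t]$ has second moment $\lesssim|t-s|^2$. Next apply It\^o's formula to $F^\ep$ forward and backward in time on this interval, and subtract. Since
\[
(L^\kappa-L^{-\kappa})F^\ep=-2\kappa D^*(g\otimes(S_0\times b)),
\]
we find that $H^\ep_t-H^\ep_s$ is half the difference of a forward and a backward martingale increment, each with bracket at most $2\|g\|^2|t-s|$. Hence
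\begin{equation}\label{four}
\E\big[(H^\ep_t-H^\ep_s)^4\big]\lesssim\|g\|^4|t-s|^2,
\end{equation}
and Kolmogorov's criterion applies both to $H^\ep$ and to the integral.
\end{proof}

The next lemma is the usual $H^{-1}$ bound for additive functionals.

\begin{lem}\label{lem.kv}
If $Z\in\bV$ is in the domain of $D^*$, then, for all $t>0$,
\[
\E\Big[\Big(\int_0^tD^*Z(S(s))\,ds\Big)^2\Big]\le25\,t\,\|Z\|^2 .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{lem.dyn}, there are $G_j\in\cC$ with $(t^{-1}-L^\kappa)G_j\to D^*Z$ in $L^2(\mu)$. Testing with $G_j$ gives
\[
t^{-1}\|G_j\|^2+\|DG_j\|^2\le\|Z\|\|DG_j\|+o(1)\|G_j\|,
\]
so that $\|DG_j\|\le\|Z\|+o(1)$ and $\|G_j\|\le\sqrt t\|Z\|+o(1)$. By It\^o's formula, the $L^2$-norm of $\int_0^t(t^{-1}-L^\kappa)G_j(S(s))ds$ is at most $3\|G_j\|+\sqrt{2t}\|DG_j\|$. The claim follows on letting $j\to\infty$.
\end{proof}

\subsection{The divergence of a modulated harmonic field}\label{ss.key}
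The following estimate is where the long range of $J$ is used.

\begin{lem}\label{lem.key}
Assume \eqref{J}, \eqref{mu}, \eqref{IR} and \eqref{LR}. Let $u\in\cK$ and let $g$ be given by \eqref{g}. Then $g\otimes u$ is in the domain of $D^*$ and
\[
\lim_{\ep\to0}\frac1{a_\ep}\,\E\Big[\Big(D^*(g\otimes u)-\sum_x(\Theta g)_x\,\E[u]\cdot S_x\Big)^2\Big]=0 .
\]
\end{lem}

\begin{proof}
Let $\pi_\ep(y)=\frac12J(y)N_\ep(y)^2$, so that $\sum_y\pi_\ep(y)=\la g,\Theta g\ra\lesssim a_\ep$. For $w\in\cH_\infty$, \eqref{boch} and \eqref{Lg} give
\[
\|D^*(g\otimes w)\|^2\le\|g\|^2\la w,\cL_0w\ra+\sum_y\pi_\ep(y)\,\E[w\cdot\tau_yw].
\]
Keeping $\ep$ fixed, let $w\to u$ with $\cL_0w\to0$. It follows that $g\otimes u$ is in the domain of $D^*$ and
\[
\|D^*(g\otimes u)\|^2\le\sum_y\pi_\ep(y)\,\E[u\cdot\tau_yu].
\]
The function $\Phi=\sum_x(\Theta g)_x\E[u]\cdot S_x$ is smooth and has mean zero. An integration by parts and \eqref{IR} give, respectively,
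\[
\E[\Phi\,D^*(g\otimes u)]=|\E[u]|^2\la g,\Theta g\ra\ \ \text{and}\ \ \|\Phi\|^2\le|\E[u]|^2\la g,\Theta g\ra .
\]
Expanding the square we find, with $\tilde u=u-\E[u]$,
\begin{equation}\label{sat}
\|D^*(g\otimes u)-\Phi\|^2\le\E\Big[\tilde u\cdot\sum_y\pi_\ep(y)\tau_y\tilde u\Big].
\end{equation}

By ergodicity, $\tilde u$ is a limit in $L^2(\mu;\R^n)$ of finite sums of terms $\tau_eG-G$, with $e$ a unit vector of $\Z^d$ and $G\in L^2(\mu;\R^n)$. The operators $a_\ep^{-1}\sum_y\pi_\ep(y)\tau_y$ are uniformly bounded. Hence the right-hand side of \eqref{sat} is $o(a_\ep)$, provided that
\begin{equation}\label{reiter}
\sum_y|\pi_\ep(y+e)-\pi_\ep(y)|=o(a_\ep).
\end{equation}
To check this, fix $\eta>0$. By \eqref{LR}, $|\sqrt{J(y+e)}-\sqrt{J(y)}|\le\eta\sqrt{J(y)}$ outside a finite set, and on that set $N_\ep(y)\le C_\eta\ep$. Moreover, $|N_\ep(y+e)-N_\ep(y)|\le N_\ep(e)\lesssim\ep$. Therefore
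\[
\big\|\sqrt{\pi_\ep(\cdot+e)}-\sqrt{\pi_\ep}\big\|_{\ell^2}\le C_\eta\ep+\eta\big\|\sqrt{\pi_\ep}\big\|_{\ell^2}.
\]
Since $\ep^2=o(a_\ep)$ and $\eta$ is arbitrary, the left-hand side is $o(\sqrt{a_\ep})$, and \eqref{reiter} follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The proof of Theorem~\ref{thm.lr}}\label{ss.lrproof}

\subsubsection{The perturbed test function}
Fix $b\in e_n^\perp$ and $f$. By \eqref{cell} and Lemma~\ref{lem.dec},
\[
\sigma v_b=u+u'\ \ \text{with}\ \ u\in\cK\ \ \text{and}\ \ u'\in\cY .
\]
Since $u'\perp\ol c$ for all $c\in\R^n$, we have $\E[u']=0$ and thus $\E[u]=\Gamma b$. Given $\eta>0$, choose $w,w'\in\cH_\infty$ such that $\|\chi_b-\ol D\delta w\|+\|u'-Rw'\|\le\eta$, and set
\[
G^\ep=F^\ep+D^*(g\otimes w)=\sum_xg_x\tau_x(b\cdot S_0+\delta w).
\]
By \eqref{boch} and \eqref{mod}, with $C$ independent of $\eta$,
\begin{equation}\label{G}
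\lim_{\ep\to0}\sqrt{a_\ep}\,\|G^\ep-F^\ep\|=0\ \ \text{and}\ \ \limsup_{\ep\to0}\|DG^\ep-g\otimes v_b\|\le C\eta .
\end{equation}
Consider the field
\[
Z^\ep=\sigma DG^\ep-g\otimes u-(\cL-DD^*)(g\otimes w').
\]
It follows from \eqref{comm}, \eqref{mod} and \eqref{G} that
\begin{equation}\label{fd}
-L^\kappa G^\ep=D^*(g\otimes u)+D^*Z^\ep\ \ \text{and}\ \ \limsup_{\ep\to0}\|Z^\ep\|\le C\eta .
\end{equation}

We apply It\^o's formula to $\sqrt{a_\ep}\,G^\ep$ on $[0,t/a_\ep]$ and use \eqref{fd}. By Lemma~\ref{lem.kv}, the contribution of $D^*Z^\ep$ has $L^2$-norm at most $5\sqrt t\|Z^\ep\|$. By Lemma~\ref{lem.key} and stationarity, replacing $D^*(g\otimes u)$ by $\sum_x(\Theta g)_x\Gamma b\cdot S_x$ costs $\sqrt{a_\ep}\,(t/a_\ep)\,o(\sqrt{a_\ep})=o(1)$. The boundary terms and the martingale are controlled by \eqref{G}. Letting first $\ep\to0$ and then $\eta\to0$, we obtain, for each $t$ and in $L^2$,
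\begin{equation}\label{approx}
Y^\ep_t(fb)-Y^\ep_0(fb)+\int_0^ta_\ep^{-1/2}\sum_x(\Theta g)_x\,\Gamma b\cdot S_x(s/a_\ep)\,ds-M^\ep_t(fb)\to0,
\end{equation}
where
\[
M^\ep_t(fb)=\sqrt{2a_\ep}\int_0^{t/a_\ep}\sum_xg_x\,\tau_xv_b(S(s))\cdot dB_x(s).
\]
By \eqref{erg} and \eqref{Gamma}, the bracket of $M^\ep(fb)$ and $M^\ep(f'b')$ at time $t$ converges in $L^1$ to $2\gamma t\la fb,f'b'\ra$. The martingale central limit theorem \cite[Theorem 7.1.4]{EK} then shows that finitely many of these martingales converge jointly to the corresponding marginals of $\sqrt{2\gamma}\,W$.

\subsubsection{The identification of the limit}
Let $Y$ be a limit in law of $Y^\ep$ along a subsequence. It is stationary and, by \eqref{var},
\begin{equation}\label{varlim}
\E[Y_t(\phi)^2]\le\int_{\R^d}|\hat\phi|^2\psi^{-1}dk .
\end{equation}
Fix an annulus $K=\{1/\rho<|k|<\rho\}$, and let $L^2_K$ be the space of those $\phi\in L^2(\R^d;e_n^\perp)$ with $\hat\phi=0$ outside $K$. By \eqref{varlim}, $Y_t$ extends continuously to $L^2_K$. On this space $\mathcal A=\Gamma\Psi$ is bounded and, since $\gamma>0$, $\|e^{-t\mathcal A}\|\le e^{-ct}$ for some $c>0$.
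\smallskip

Let $\hat f,\hat f'\in C^\infty_c(K)$. By \eqref{IR}, for small $\ep$ the integrand in \eqref{approx} differs from $Y^\ep_s(f'\,\Gamma b)$ by a term with second moment at most $\int|\psi_\ep\hat f-\hat f'|^2\psi_\ep^{-1}dk$. We may thus pass to the limit in \eqref{approx}, letting $\ep\to0$ and then $f'\to\Psi f$ in $L^2$. By linearity and density we conclude that
\[
M_t(\phi)=Y_t(\phi)-Y_0(\phi)+\int_0^tY_s(\mathcal A\phi)\,ds\ \ \text{for}\ \ \phi\in L^2_K
\]
has the law of $\sqrt{2\gamma}\,W$ restricted to $L^2_K$. Duhamel's formula gives
\[
Y_t(\phi)=Y_0(e^{-t\mathcal A}\phi)+M_t(\phi)-\int_0^tM_s(\mathcal Ae^{-(t-s)\mathcal A}\phi)\,ds .
\]
The last two terms form the Wiener integral $\int_0^t\la e^{-(t-s)\mathcal A}\phi,dM_s\ra$, and the first tends to $0$ in $L^2$ as $t\to\infty$. We shift all times by $T$, use stationarity and let $T\to\infty$. This shows that, on $L^2_K$, $Y$ has the finite dimensional distributions of \eqref{OU}. Since $K$ is arbitrary, \eqref{varlim} extends the conclusion to $\cS$, and the proof is complete. \qed

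\section{The scaling limit for couplings with a finite second moment}\label{sec.sr}

When $a_\ep=\ep^2$, the estimate \eqref{reiter} fails. In place of Lemma~\ref{lem.key}, we homogenize $\cL$ on all of $\cK$.

\subsection{The assumptions and result}
We assume that
\begin{equation}\label{SR}
\kappa=0\ \ \text{and}\ \ \sum_x|x|^2J(x)<\infty,
\end{equation}
and set $a_\ep=\ep^2$ and $\psi(k)=\frac12\sum_xJ(x)(k\cdot x)^2$.

\begin{thm}\label{thm.sr}
Assume \eqref{J}, \eqref{mu} and \eqref{SR}. Then, as $\ep\to0$, $Y^\ep-Y^\ep_0$ converges in law in $C([0,\infty);\cS')$ to a centered Gaussian process $Z$ with stationary increments and independent components. There are measures $\nu_k$ on $[0,1]$, of mass $\gamma$ and depending only on $k/|k|$, such that, for $|b|=1$,
\begin{equation}\label{cov}
\E[Z_t(fb)^2]=2\int_{\R^d}|\hat f(k)|^2\int_0^t\!\!\int_{[0,1]}e^{-\lambda\psi(k)s}\,\nu_k(d\lambda)\,ds\,dk .
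\end{equation}
If \eqref{IR} also holds, then $\int\lambda^{-1}\nu_k(d\lambda)\le1$ for a.e.\ $k$, and
\begin{equation}\label{two}
m^2V_t(f)\le\E[Z_t(fb)^2]\le V_t(f),\ \ \text{where}\ \ V_t(f)=2\int_{\R^d}|\hat f|^2\,\frac{1-e^{-t\psi}}{\psi}\,dk .
\end{equation}
\end{thm}

Note that $V_t(f)$ is the variance of the increment of \eqref{she} with $\gamma=1$, and that, for the nearest neighbor model in $d\geq3$, \eqref{IR} gives $m^2\ge1-C/\beta$. Equation \eqref{she} itself corresponds to $\nu_k$ being the point mass of weight $\gamma$ at $\lambda=\gamma$. Whether this holds under \eqref{SR} remains open.

\subsection{The homogenization of $\cL$}
In this section $\cH$ and $\bV$ are complexified. Up to a bounded operator, $\cL$ is the direct sum of the translates of $-P_0L$. Hence, by Lemma~\ref{lem.dec}, it is essentially self-adjoint on $\bV_\infty$. We keep the names $L$, $D$ and $\cL$ for the closures. For $F\in\cC$, $X\in\bV_\infty$ and $\lambda>0$, \eqref{comm} gives
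\[
\la D(\lambda-L)^{-1}F,(\lambda+\cL)X\ra=\la(\lambda-L)^{-1}F,(\lambda-L)D^*X\ra=\la DF,X\ra .
\]
Thus $D(\lambda-L)^{-1}F=(\lambda+\cL)^{-1}DF$ and, by the uniqueness of Laplace transforms,
\begin{equation}\label{inter}
De^{tL}F=e^{-t\cL}DF .
\end{equation}

The map $X\mapsto\hat X(p)=\sum_xe^{-ip\cdot x}\tau_{-x}X_x$ is unitary from $\bV$ to $L^2([-\pi,\pi]^d;\cH)$. It sends $g\otimes u$ to $\hat g(p)u$, and it turns $\cL$ into the family of self-adjoint operators
\[
\cL_p=\cL_0+\sum_yJ(y)(1-e^{ip\cdot y})P_0\tau_y .
\]
By \eqref{boch}, $\cL_p\ge0$ for a.e.\ $p$. Since $\cL_p-\cL_0$ is norm continuous, this holds for all $p$.

\begin{lem}\label{lem.hom}
Assume \eqref{J}, \eqref{mu} and \eqref{SR}. There are self-adjoint operators $\cM(k)$ on $\cK$, quadratic in $k\in\R^d$, such that $0\le\cM(k)\le\psi(k)$ and, for all $t>0$ and $z\in\cH$,
\[
\lim_{\ep\to0}e^{-t\ep^{-2}\cL_{\ep k}}z=e^{-t\cM(k)}Qz\ \ \text{in}\ \ \cH .
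\]
\end{lem}

\begin{proof}
In operator norm, $\cL_{\ep k}-\cL_0=\ep K_1+\ep^2K_2+o(\ep^2)$, where
\[
K_1=-i\sum_yJ(y)(k\cdot y)P_0\tau_y\ \ \text{and}\ \ K_2=\frac12\sum_yJ(y)(k\cdot y)^2P_0\tau_y
\]
are self-adjoint and $\|K_2\|\le\psi(k)$. Let $v\in\cK$ and let $w$ be in the domain of $\cL_0^{1/2}$. The quadratic form of $\cL_{\ep k}$ at $v+\ep w$ is
\[
\ep\la v,K_1v\ra+\ep^2\big(\|\cL_0^{1/2}w\|^2+2\,{\rm Re}\la K_1v,w\ra+\la v,K_2v\ra\big)+o(\ep^2),
\]
and it is nonnegative for $\ep$ of either sign. The first term therefore vanishes, and
\[
|\la K_1v,w\ra|^2\le\la v,K_2v\ra\|\cL_0^{1/2}w\|^2 .
\]
The range of $\cL_0^{1/2}$ is dense in $\cK^\perp$, so there is a unique $Tv\in\cK^\perp$ such that, for all $w$,
\begin{equation}\label{T}
\la K_1v,w\ra=\la Tv,\cL_0^{1/2}w\ra,
\end{equation}
and $\|Tv\|^2\le\la v,K_2v\ra$. The operator $T$ is linear in $k$. We set $\cM(k)=QK_2Q-T^*T$, which satisfies the claimed bounds.
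\smallskip

Fix $\lambda>0$ and let $u_\ep$ solve
\begin{equation}\label{res}
\lambda u_\ep+\ep^{-2}\cL_{\ep k}u_\ep=z .
\end{equation}
Then $\|u_\ep\|\lesssim1$ and $\la u_\ep,\cL_{\ep k}u_\ep\ra\lesssim\ep^2$. The substitute for ellipticity is the identity
\[
2\cL_p=\cL_0+\cL_{2p}+\sum_yJ(y)(1-e^{ip\cdot y})^2P_0\tau_y,
\]
which, since $\cL_{2p}\ge0$, implies $\cL_0\le2\cL_p+2\theta(p)$. It follows that $\zeta_\ep=\ep^{-1}\cL_0^{1/2}u_\ep$ is bounded. Along a subsequence, $u_\ep\rightharpoonup u\in\cK$ and $\zeta_\ep\rightharpoonup\zeta\in\cK^\perp$.
\smallskip

Testing \eqref{res} with $\ep w$ gives, in the limit, $\la\zeta,\cL_0^{1/2}w\ra+\la K_1u,w\ra=0$, that is, $\zeta=-Tu$. Testing it with $v\in\cK$ and using \eqref{T} gives
\[
\lambda\la u,v\ra+\la\zeta,Tv\ra+\la u,K_2v\ra=\la z,v\ra .
\]
Hence $u=(\lambda+\cM(k))^{-1}Qz$, and the whole family converges weakly.
\smallskip

The functions $(\lambda+\cdot)^{-1}$, $\lambda>0$, span a dense subspace of $C_0([0,\infty))$. Thus $e^{-t\ep^{-2}\cL_{\ep k}}z\rightharpoonup e^{-t\cM(k)}Qz$ for all $t>0$. The same statement at time $2t$ gives the convergence of the norms.
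\end{proof}

\subsection{The proof of Theorem~\ref{thm.sr}}
Let $F^\ep$ be given by \eqref{F}, with $|b|=1$. The proof of \eqref{four} applies, with $H^\ep=Y^\ep(fb)$. This gives the tightness of $Y^\ep-Y^\ep_0$ and the uniform integrability of its squares. It also allows us to consider only those $f$ with $\hat f\in C^\infty_c(\R^d)$, for which $\hat g(\ep k)=\ep^{-d/2}\hat f(k)$ in $[-\pi/\ep,\pi/\ep]^d$ if $\ep$ is small.
\smallskip

We begin with the covariance. By reversibility and \eqref{inter},
\begin{equation}\label{gk}
\begin{split}
\E\big[(Y^\ep_t(fb)-Y^\ep_0(fb))^2\big]&=2\int_0^t\la DF^\ep,e^{-s\ep^{-2}\cL}DF^\ep\ra\,ds\\
&=2\int_0^t\!\!\int|\hat f(k)|^2\la\ol b,e^{-s\ep^{-2}\cL_{\ep k}}\ol b\ra\,dk\,ds .
\end{split}
\end{equation}
By Lemma~\ref{lem.hom}, this converges to \eqref{cov}, where $\nu_k$ is the spectral measure of $\cM(k)/\psi(k)$ at $v_b=Q\ol b$. Its mass is $\gamma$ by Theorem~\ref{thm.cor}. The symmetry in \eqref{mu} shows that $\nu_k$ does not depend on $b$ and that orthogonal components of $Y^\ep$ are uncorrelated. Since the increments are stationary, the covariance of every limit point is determined.
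\smallskip

It remains to show that the limit points are Gaussian. By stationarity, we may consider $Y^\ep_{T+t}-Y^\ep_T$ with $T$ large. It\^o's formula, which extends from the core $\cC$ to the domain of $L$, and \eqref{inter} give
\begin{equation}\label{rep}
Y^\ep_t(fb)=\ep\,e^{t\ep^{-2}L}F^\ep(S(0))+\sqrt2\int_0^t\sum_xX^\ep_x(t-s)(S(s/\ep^2))\cdot dB^\ep_x(s),
\end{equation}
where $X^\ep(r)=e^{-r\ep^{-2}\cL}(g\otimes\ol b)$ and $B^\ep_x(s)=\ep B_x(s/\ep^2)$. The first term contributes little to the increments, since, by the spectral theorem,
\begin{equation}\label{init}
\ep^2\big\|(e^{(T+t)\ep^{-2}L}-e^{T\ep^{-2}L})F^\ep\big\|^2\le t^2\|DF^\ep\|^2\sup_{\lambda\ge0}\lambda e^{-2\lambda T}\le\frac{t^2\|g\|^2}T .
\end{equation}

For the second term we use the following remark. Suppose that $X^\ep\in\bV$ and that $k\mapsto\ep^{d/2}\hat X^\ep(\ep k)$, extended by zero outside $[-\pi/\ep,\pi/\ep]^d$, converges to $U$ in $L^2(\R^d;\cH)$. Then
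\begin{equation}\label{qv}
\sum_x|X^\ep_x|^2\to\int\|U(k)\|^2dk\ \ \text{in}\ \ L^1(\mu).
\end{equation}
Indeed, $U$ can be approximated by finite sums $\sum_j\hat f_ju_j$ with $\hat f_j\in C^\infty_c(\R^d)$ and $u_j\in\cH$. Then $X^\ep$ is asymptotically as close to $\sum_jg_j\otimes u_j$, where $g_j$ is the profile of $f_j$, and for such sums \eqref{qv} follows from \eqref{erg}.
\smallskip

By Lemma~\ref{lem.hom} and dominated convergence, the remark applies to every finite linear combination of the fields $X^\ep(r)$ with $r>0$, possibly with different $f$ and $b$. Any finite linear combination of the stochastic integrals in \eqref{rep} is therefore the terminal value of a continuous martingale whose bracket converges in $L^1$ to a deterministic limit. By the martingale central limit theorem it is asymptotically Gaussian. Letting $T\to\infty$ and using \eqref{init}, we conclude that every limit point is Gaussian.
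\smallskip

Finally, assume \eqref{IR} and let $\hat f\in C^\infty_c(\R^d\setminus\{0\})$. By reversibility, $Y^\ep_t(fb)$ and $Y^\ep_0(fb)$ are nonnegatively correlated. Hence \eqref{gk} is at most $2\E[Y^\ep_0(fb)^2]$, and \eqref{cov} is at most $2\int|\hat f|^2\psi^{-1}dk$. Letting $t\to\infty$, and noting that $\nu_{-k}=\nu_k$, we get $\int\lambda^{-1}\nu_k(d\lambda)\le1$ for a.e.\ $k$. Then \eqref{two} follows from $\gamma\ge m^2$ and the inequalities
\[
1-e^{-s}\le\lambda^{-1}(1-e^{-\lambda s})\le\lambda^{-1}(1-e^{-s})\ \ \text{for}\ \ s\ge0\ \ \text{and}\ \ 0<\lambda\le1. 
\]
The proof is complete. \qed

\appendix
\section{}

We collect here the facts about the dynamics and the Gibbs measures which were used above. Results of the first kind are classical (see \cite{HoS,AKR}). We include a proof because $J$ may have infinite range and $\kappa$ need not vanish.
\smallskip

The coefficients of the equation for $S_x$ are Lipschitz continuous with respect to $|S_x-S_x'|+\sum_yJ(x-y)|S_y-S_y'|$. Picard iteration in the norm $\sup_x\E[\sup_{t\le T}|S_x(t)|^2]^{1/2}$ therefore gives a unique strong solution of \eqref{sde}.

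\begin{lem}\label{lem.dyn}
Assume \eqref{J} and let $\mu$ be a Gibbs measure. For each $\lambda>0$, $(\lambda-L^\kappa)\cC$ is uniformly dense in the continuous functions. The measure $\mu$ is invariant for \eqref{sde}, $\cC$ is a core for the generator in $L^2(\mu)$, and the semigroups with parameters $\kappa$ and $-\kappa$ are adjoint.
\end{lem}

\begin{proof}
Let $F$ be a smooth function of finitely many spins, and let $\Lambda$ be a finite set containing their sites. Let $L_\Lambda$ be the generator of the system in $\Lambda$ with all other spins removed, and set $F_t=e^{tL_\Lambda}F$. An infinitesimal rotation of $S_x$ commutes with the Laplacians, and its commutator with the drift, applied to $F_t$, is bounded by $C(|D_xF_t|+\sum_yJ(x-y)|D_yF_t|)$. By Duhamel's formula, $q_x(t)=\|D_xF_t\|_\infty$ satisfies
\[
q_x(t)\le Cq_x(0)+C\int_0^t\Big(q_x(s)+\sum_yJ(x-y)q_y(s)\Big)ds .
\]
Iterating, we find $q_x(t)\le\ol q_x$ for $t\le T$, with $\ol q$ summable and independent of $\Lambda$. Hence, as $\Lambda\uparrow\Z^d$,
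\[
\sup_{t\le T}\|(L^\kappa-L_\Lambda)F_t\|_\infty\le C\sum_x\ol q_x\sum_{y\notin\Lambda}J(x-y)\to0 .
\]
For $G=\int_0^Te^{-\lambda t}F_t\,dt$ this gives $(\lambda-L^\kappa)G=F-e^{-\lambda T}F_T+o(1)$, and the density follows.
\smallskip

By It\^o's formula, the resolvent of the process maps $(\lambda-L^\kappa)G$ to $G$ for all $G\in\cC$. The remaining claims follow from the density and the identities $\E[L^\kappa G]=0$ and $\E[G'L^\kappa G]=\E[G\,L^{-\kappa}G']$ on $\cC$.
\end{proof}

We turn to \eqref{mu} and \eqref{IR}. Assume that
\begin{equation}\label{RP}
\begin{cases}
\text{$J\neq0$ is a finite nonnegative combination of the nearest neighbor coupling}\\
\text{and of couplings $|x|^{-s}$ with $s>d$, for the Euclidean or the $\ell^1$-norm.}
\end{cases}
\end{equation}
These couplings are reflection positive. Consequently, the Gibbs measures on even tori, with the periodized coupling and a constant external field $He_n$, satisfy the Gaussian domination bound (see \cite{FSS,FILS} and \cite[Section 5]{Bis})
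\begin{equation}\label{GD}
\E\big[e^{\la\Theta u,S\ra}\big]\le e^{\la u,\Theta u\ra/2}\ \ \text{for all deterministic $\R^n$-valued $u$}.
\end{equation}
Let $\mu_+$ be any limit point of these measures when first the size of the torus tends to infinity and then $H\downarrow0$. It is a translation invariant Gibbs measure with magnetization $me_n$, where the spontaneous magnetization $m$ is the right derivative of the pressure at $H=0$. Since we do not know that $\mu_+$ is ergodic for every $n$, we pass to its ergodic components.

\begin{lem}\label{lem.phase}
Assume \eqref{RP} and $m>0$. Then almost every ergodic component of $\mu_+$ satisfies \eqref{mu} and \eqref{IR}.
\end{lem}

\begin{proof}
In this proof $\E$ refers to $\mu_+$, unless we are on a torus, and $\mathcal I$ is the $\sigma$-algebra of translation invariant events. The ergodic components are Gibbs measures, and the magnetization of a translation invariant Gibbs measure is a subgradient of the pressure at zero field (see \cite[Chapters 14 and 16]{Geo}). It therefore has norm at most $m$. Since $\E[S_0]=me_n$, it follows that $\E[S_0|\mathcal I]=me_n$ a.s.
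\smallskip

The bound \eqref{GD} passes to $\mu_+$ for finitely supported $u$. We apply it to $\sum_{i=1}^lu(\cdot-x_i)$ and average over $x_1,\dots,x_l$ in a large box. Since $J$ is summable, the cross terms on the right-hand side disappear in the limit, and the ergodic theorem gives
\[
\E\Big[\E\big[e^{\la\Theta u,S\ra}\big|\mathcal I\big]^l\Big]\le e^{l\la u,\Theta u\ra/2}.
\]
Letting $l\to\infty$, we see that almost every component satisfies \eqref{GD}, first for rational $u$ and then for all finitely supported $u$. An expansion to second order in $u$ shows that, away from $p=0$, the spectral measure of the centered spins is at most $\theta(p)^{-1}I\,dp$. By ergodicity it has no atom at $0$, and \eqref{IR} follows.
\smallskip

For the symmetry we use the embedded Ising model and its random cluster representation \cite{Wol,ES}. Fix a unit vector $b\perp e_n$ and let $s_x=b\cdot S_x$. On a torus, given all $|s_x|$ and $S_x-s_xb$, the signs of the $s_x$ form an Ising ferromagnet in zero field. They are thus obtained by giving independent uniform signs to the clusters of a random graph. In particular $\E[s_ys_z]=\E[|s_y||s_z|{\bf 1}_{y\leftrightarrow z}]$. Since the law of $S_y$ has a bounded density, we get, for all $\eta>0$,
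\[
\E[{\bf 1}_{y\leftrightarrow z}]\le\eta^{-2}\E[s_ys_z]+C\eta .
\]
Let $F$ be a continuous function of the spins in a finite set $\Lambda$, which is odd under $S\mapsto S-2(b\cdot S)b$. If no cluster meets both $\Lambda$ and $\Lambda+x$, then flipping the clusters which meet $\Lambda$ changes the sign of $F\,\tau_xF$. Hence
\[
\E[F\,\tau_xF]\le\|F\|_\infty^2\sum_{y,z\in\Lambda}\big(\eta^{-2}\E[s_ys_{z+x}]+C\eta\big).
\]
This inequality passes to $\mu_+$. We average over $x$, use $\E[s_0|\mathcal I]=0$ and let $\eta\to0$, to find $\E[F|\mathcal I]=0$. Taking countable dense families of $b$ and $F$, we conclude that almost every component is invariant under all reflections which fix $e_n$. These reflections generate the group in \eqref{mu}.
\end{proof}

\end{document}
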